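\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{theorem}{Theorem}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\tP}{\widetilde{\mathbb{P}}}
\newcommand{\tE}{\widetilde{\mathbb{E}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\sgn}{sign}

\begin{document}
\title{Proof of the zero temperature RSB transition\\ in Bethe Lattice Spin Glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Bethe lattice spin glass with couplings $J=\pm1$ and Gaussian fields of variance $H^2$ is predicted to undergo a Replica Symmetry Breaking (RSB) transition at zero temperature. The associated order parameter $Y(w)$, defined through a repulsion of strength $\epsilon$ from the ground state, has been estimated numerically for connectivity $z=3$.

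We prove that the transition exists for every $z\ge3$, and that it occurs exactly at the field $H_C$ where the cavity solution loses linear stability. For $H\ge H_C$, $Y(w)$ is exponentially small in the system size at every $w<1$. For $H<H_C$, it lies between two positive constants, independent of $\epsilon$, on a fixed interval below $w=1$. In particular there are excitations that reverse a finite fraction of the spins at a cost of order one. The support of $Y$ shrinks to the point $w=1$ as $H\uparrow H_C$. Ultrametricity is not assumed, and no auxiliary interaction is added to the model.
\end{abstract}

\section{Introduction}
\label{intro}
At zero temperature, Replica Symmetry Breaking (RSB) makes a concrete prediction: some configurations differ from the ground state on a finite fraction of the sites, and yet their excess energy stays finite in the thermodynamic limit. Franz and Parisi \cite{FP} showed, assuming an ultrametric tree of states with exponentially distributed energies, that these excitations are described by a single function $Y(w)$.

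De Santis and Parisi \cite{DP} estimated $Y(w)$ for the Bethe lattice spin glass (BLSG) with $z=3$ in a Gaussian field, using up to $3200$ spins. Their extrapolations indicate a non-trivial function below a critical field $H_C\simeq1.037$, a support that closes at $H_C$, and little dependence on the probing strength $\epsilon$. The interpretation relies on ultrametricity, and the extrapolated function does not become completely trivial above $H_C$.

The location of $H_C$ comes from a stability analysis within the cavity method \cite{MP,PPR,PRR}. In the same framework, Perrupato \emph{et al.} \cite{PAPRR} studied the extreme values that a cavity field can take, and their separation at the critical point. That work is the closest predecessor of our analysis on the tree.

Rigorous results concern other situations. In zero field, transition temperatures are known for some diluted models \cite{GT,CLMS}. In a field, the de Almeida--Thouless line has been established for the fully connected model \cite{Chen,Lop}, and local overlaps have been identified for the Edwards--Anderson model in the limit of infinite dimension \cite{ALMP}. The M\'ezard--Parisi formula has recently been proved for diluted models with Poisson degrees \cite{Pan,OAI}. It gives the free energy as an infimum, but does not by itself locate a transition or resolve energies of order one. Chatterjee \cite{Cha} constructed large excitations of short range models whose cost is small compared with their interface, without being bounded. We know of no earlier proof of a sharp transition in a field for a spin glass of fixed connectivity.

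Here we prove such a transition, on both sides of $H_C$ and for all $z\ge3$. The main idea is geometric. If the droplet obtained by forcing one spin to flip were always of size $o(N)$, it would look locally like a branching process, which is supercritical for $H<H_C$. But small subsets of a random regular graph have too few edges to look like a supercritical tree from a typical point. A reweighting of the disorder turns this contradiction into an exponential bound on the energy gap.

We first define $Y(w)$ at finite size and derive some exact identities (Sec.~\ref{sec:RSB}). We then describe the model (Sec.~\ref{sec:model}) and develop the tools (Sec.~\ref{sec:approach}). The theorem is stated and proved in Sec.~\ref{sec:results}, and Sec.~\ref{sec:end} lists what remains open.

\section{The RSB order parameter}
\label{sec:RSB}
Consider $N$ Ising spins with Hamiltonian $\cH_0(\sigma)=U(\sigma)-h\cdot\sigma$. For now $U$ is any fixed function. The $h_i$ are independent centered Gaussians with variance $H^2>0$ and density $\varphi_H$. The ground state $\sigma^0$ is almost surely unique. Set
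\[
q(\sigma)=\frac{\sigma\cdot\sigma^0}{N},\qquad \Delta(\sigma)=\cH_0(\sigma)-\cH_0(\sigma^0).
\]
The $\epsilon$-coupled Hamiltonian is $\cH_0+\epsilon q$, with $\epsilon>0$. Following \cite{FP,DP}, define
\begin{equation}\label{eq:Y}
\begin{gathered}
W_\epsilon=\min_\sigma\Big\{q(\sigma)+\frac{\Delta(\sigma)}{\epsilon}\Big\}\le1,\\
Q_{N,\epsilon}(w)=\P(W_\epsilon\ge w),\qquad Y_{N,\epsilon}(w)=-\frac1\epsilon\log Q_{N,\epsilon}(w).
\end{gathered}
\end{equation}
The function $Y_{N,\epsilon}$ is nondecreasing. In the RSB theory its limit is independent of $\epsilon$ and is the primitive of the zero temperature Parisi function. It vanishes for all $w<1$ in a replica symmetric phase.

We shall study $Y$ through critical droplets, a notion we take from \cite{NS}. The \emph{effective field} at site $i$ is
\[
b_i=\tfrac12\Big(\min_{\sigma_i=-1}\cH_0-\min_{\sigma_i=+1}\cH_0\Big)=h_i-\theta_i ,
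\]
and the \emph{droplet} $S_i$ is the set on which these two constrained minimizers differ. Neither $S_i$ nor $\theta_i$ depends on $h_i$. Let $h^{(i)}$ be $h$ with $h_i$ replaced by $\theta_i$. Finally, let $\epsilon^*$ be the value of $\epsilon$ at which the ground state of $\cH_0+\epsilon q$ first changes, and $S^*$ the set of spins that flip there.

\begin{lemma}\label{lem:exact}
(i) At every $N$,
\begin{equation}\label{eq:atom}
Q_{N,\epsilon}(1)=\E\exp\Big(-\frac{\epsilon\,h\cdot\sigma^0}{NH^2}-\frac{\epsilon^2}{2NH^2}\Big).
\end{equation}
(ii) For bounded measurable $A$, the sum $\sum_i\E[\varphi_H(\theta_i)A(h^{(i)},S_i,i)]$ is unchanged if $A(h,S,i)$ is replaced by $|S|^{-1}\sum_{l\in S}A(h,S,l)$.

\noindent(iii) For $s,\delta>0$, the probability $\P(\epsilon^*<s,\ |S^*|\ge\delta N)$ is at least
\[
\frac2N\sum_i\int_0^s\E\Big[\varphi_H(\theta_i)\,\one_{\{|S_i|\ge\delta N\}}
\exp\Big(-\frac{t\|h^{(i)}\|_1}{NH^2}-\frac{t^2}{2NH^2}\Big)\Big]dt .
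\]
\end{lemma}

\begin{proof}
Let $\gamma$ be the density of $h$, and $C_\sigma$ the convex polyhedron of fields for which $\sigma$ is a ground state. It is mapped into itself by adding positive multiples of $\sigma$. On $C_\sigma$, the coupling replaces $h$ by $h-\epsilon\sigma/N$. Hence $Q_{N,\epsilon}(1)=\sum_\sigma\int_{C_\sigma}\gamma(h+\epsilon\sigma/N)\,dh$, which is (i).

If $\sigma$ and $\tau$ differ on $S$, the face $F_{\sigma\tau}=C_\sigma\cap C_\tau$ lies in a hyperplane $\sum_{l\in S}\sigma_lh_l=\mathrm{const}$. Since the coefficients are $\pm1$, the measure $d\ell=\prod_{l\ne i}dh_l$ on this hyperplane is the same for all $i\in S$. Almost every line in direction $i$ meets exactly one face with $i\in S$, and does so at $h^{(i)}$. Thus the sum in (ii) equals
\[
\sum_{\{\sigma,\tau\}}\int_{F_{\sigma\tau}}\sum_{i\in S}A(h,S,i)\,\gamma(h)\,d\ell ,
\]
which proves (ii).

The fields in $C_\sigma$ whose first jump is to $\tau$ are the points $h+t\sigma/N$ with $h\in F_{\sigma\tau}$ and $t=\epsilon^*>0$. The volume element is $(|S|/N)\,d\ell\,dt$. Use $\sigma\cdot h\le\|h\|_1$ in $\gamma(h+t\sigma/N)$, sum over ordered pairs $(\sigma,\tau)$, and apply the last display. This gives (iii).
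\end{proof}

A Gaussian shift along a spin configuration is also used, for a different purpose, in \cite{ALMP}. Jensen's inequality in \eqref{eq:atom}, with $h\cdot\sigma^0\le\|h\|_1$, gives
\begin{equation}\label{eq:upper}
Y_{N,\epsilon}(w)\le\frac{\sqrt{2/\pi}}{H}+\frac{\epsilon}{2NH^2}\qquad(w\le1).
\end{equation}

\section{The model}
\label{sec:model}
Let $G$ be a uniformly random simple $z$-regular graph on $N$ vertices, with $z\ge3$ fixed and $zN$ even. Put $k=z-1$. The Hamiltonian is
\[
\cH_0(\sigma)=-\sum_{\langle i,j\rangle}J_{ij}\sigma_i\sigma_j-\sum_ih_i\sigma_i ,
\]
with independent uniform signs $J_{ij}$. From now on $\P$ also averages over $G$ and $J$. Note that $|\theta_i|\le z$, and that a field with $|h_i|>z$ pins the spin at $i$.

We use two standard properties of $G$ \cite{Wor}:
\begin{itemize}
\item[(G1)] For fixed $n$ and $r$, with probability tending to one, the balls of radius $r$ around the vertices $1,\dots,n$ are disjoint trees.
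\item[(G2)] For each $\eta>0$ there is $\delta_0>0$ such that, with probability tending to one, every set $S$ with $|S|\le\delta_0N$ spans at most $(1+\eta)|S|$ edges.
\end{itemize}
For (G2), the expected number of offending sets of size $s\le N/4$ in the pairing model is at most $(eN/s)^s\,2^{zs}(2s/N)^{(1+\eta)s}$, and the pairing is simple with probability bounded below.

On a tree, a spin with cavity field $x$ exerts the \emph{bias} $J\cl(x)$ on its parent, where $\cl(x)=\max(-1,\min(1,x))$. Since the fields are symmetric, the signs $J$ can be gauged away. For a law $\nu$ on $[-1,1]$, let $T\nu$ be the law of
\[
\cl(h+u_1+\dots+u_k),\qquad h\sim\varphi_H,\quad u_i\sim\nu .
\]
In such sums all variables are independent, $h$ is a single Gaussian field, and a bias is any variable with values in $[-1,1]$.

For symmetric $\nu$, let $\lambda(\nu)$ be the largest eigenvalue of
\begin{equation}\label{eq:K}
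Kf(x)=k\int_{-1}^1g(x-y)f(y)\,dy,\qquad g=\varphi_H*\nu^{*(k-1)},
\end{equation}
on $L^2[-1,1]$. The kernel is symmetric, continuous and positive, so this eigenvalue is simple and dominant, with a positive continuous eigenfunction. At a fixed point of $T$, the equation $\lambda=1$ is the linear stability condition of the cavity method.

The laws $T^r\delta_1$ decrease stochastically to a fixed point $\mu_+$, which describes the extreme boundary condition. We set
\begin{equation}\label{eq:m}
m(H)=\E\sgn(h+u_1+\dots+u_z),\qquad u_i\sim\mu_+ .
\end{equation}
This is the spontaneous magnetization of the random field ferromagnet on the tree.

\begin{proposition}\label{prop:Hc}
For $H^2\ge k-1$, the map $T$ has a unique symmetric fixed point $\mu_H$. There is a unique $H_C>\sqrt{k-1}$ at which $\lambda(\mu_{H_C})=1$. Moreover:
\begin{itemize}
\item[(i)] if $0<H<H_C$, every symmetric fixed point $\mu$ has $\lambda(\mu)>1$;
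\item[(ii)] if $H\ge H_C$, then $\mu_+=\mu_H$ and $m(H)=0$;
\item[(iii)] $m(H)\to0$ as $H\uparrow H_C$.
\end{itemize}
\end{proposition}

For $z=3$, the cavity value of the critical field quoted in \cite{DP} is $1.037$. We do not use this number.

\section{Analytic approach}
\label{sec:approach}
The first three subsections prove Proposition~\ref{prop:Hc}. The fourth passes from the tree to the finite graph.

\subsection{Comparison of cavity fields}
Write $X\preceq X'$ if $\P(|X|\le x)\le\P(|X'|\le x)$ for all $x$. This is Birnbaum's peakedness order \cite{Bir}. We call a function \emph{unimodal} if it is nonnegative, even, and nonincreasing on $[0,\infty)$. Convolution preserves unimodality, and it also preserves log-concavity. A law $\nu$ \emph{leans right} if $\nu(A)\ge\nu(-A)$ for all Borel $A\subset(0,\infty)$.

\begin{lemma}\label{lem:comp}
Let $H^2\ge k-1$ and $X=h+u_1+\dots+u_n$, with $n\le k$ biases.
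\begin{itemize}
\item[(i)] If the biases are symmetric, $X$ has a unimodal density. Replacing a bias by a more peaked symmetric one makes $X$ more peaked.
\item[(ii)] If the biases lean right, so does $X$. Symmetrizing a bias makes $X$ more peaked.
\end{itemize}
\end{lemma}

\begin{proof}
For any $\nu$ on $[-1,1]$, the second derivative of $\log(\varphi_1*\nu)$ is $-1$ plus the variance of a law on $[-1,1]$. So $\varphi_1*\nu$ is log-concave. Splitting $h$ into independent pieces, we see that $h$ plus at most $k-1$ biases has a log-concave density.

Next we show that
\begin{equation}\label{eq:two}
\varphi_1*\nu*\nu'\ \text{ is unimodal for symmetric $\nu,\nu'$ on $[-1,1]$.}
\end{equation}
By mixing, we may take $\nu$ and $\nu'$ supported on $\pm b$ and $\pm a$. Then $-(\varphi_1*\nu)'(y)=y\varphi_1(y)\rho(y)$, where
\[
\rho(y)=e^{-b^2/2}\big(\cosh by-b\,y^{-1}\sinh by\big)
\]
is a power series in $y^2$ with nonnegative coefficients. The derivative of the triple convolution is therefore nonpositive at $x\ge a$. At $0<x<a$ it suffices that $(a+x)\varphi_1(a+x)\ge(a-x)\varphi_1(a-x)$. This holds because $\log\frac{a+x}{a-x}\ge2x/a\ge2ax$. Thus \eqref{eq:two} holds, and the first claim of (i) follows by splitting $h$ again.

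If $Z$ has an even density $f$ and $u$ is a symmetric bias, integration by parts gives
\begin{equation}\label{eq:parts}
\P(|Z+u|\le x)=\P(|Z+1|\le x)+\int_0^1\P(|u|\le a)\,[f(a-x)-f(a+x)]\,da .
\end{equation}
The bracket is nonnegative when $f$ is unimodal. This completes (i).

For (ii), condition on the $|u_i|$. Then $u_i$ equals $a$ or $-a$ with probabilities $\alpha\ge\beta$. Reflect the biases one at a time. At each step the density of $X$ is divided by
\[
\frac{\alpha R(x)+\beta}{\beta R(x)+\alpha},\qquad R(x)=\frac{f(x-a)}{f(x+a)},
\]
where $f$ is the log-concave density of the other terms. Each such factor is nondecreasing in $x$. So the density $p$ of $X$ has $p(x)/p(-x)$ nondecreasing, and $X$ leans right.

Finally, let $Z$ lean right with density $f$, let $u\sim\nu$, and let $\bar u$ be its symmetrization. Then
\begin{multline}\label{eq:sym}
\P(|Z+\bar u|\le x)-\P(|Z+u|\le x)\\
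=\frac12\int_{(0,1]}[\nu(da)-\nu(-da)]\int_{|a-x|}^{a+x}[f(y)-f(-y)]\,dy\ \ge0 . \qedhere
\end{multline}
\end{proof}

\subsection{Instability in weak fields}
The following estimate covers the range where Lemma~\ref{lem:comp} is unavailable. Its numerical constants use only tabulated values of the Gaussian density and tail.

\begin{lemma}\label{lem:weak}
If $H^2\le k-1$, every symmetric fixed point $\mu$ of $T$ has $\lambda(\mu)>1$.
\end{lemma}

\begin{proof}
Put $n=k-1$ and $\Lambda(x)=(1-|x|/2)_+$. Testing \eqref{eq:K} on a constant gives
\[
\lambda\ge(n+1)\,\E\Lambda(h+u_1+\dots+u_n).
\]

A density $f$ with mean zero and variance $v$ satisfies $\int f(x)(5v-x^2)_+dx\ge4v$. By Cauchy--Schwarz, $\|f\|_2^2\ge3/(5\sqrt{5v})>0.268/\sqrt v$, a classical bound \cite{HL}. If $X$ is $h$ plus $2l$ biases of law $\mu$, then $X$ is distributed as the difference of two independent copies of a variable $V$. We have $\E(1-|X|/s)_+=s\|f\|_2^2$, where $f$ is the density of $V$ plus a centered uniform variable of range $s$. Hence
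\begin{equation}\label{eq:tri}
\E(1-|X|/s)_+\ge\frac{0.268\,s}{\sqrt{H^2/2+l+s^2/12}} .
\end{equation}

\emph{Even $n\ge2$.} With $s=2$ we get $\lambda\ge0.536(n+1)/\sqrt{n+1/3}>1.05$.

\emph{Odd $n\ge3$.} For $0\le a\le1$, the function $\Lambda_a(x)=\frac12[\Lambda(x+a)+\Lambda(x-a)]$ is unimodal. It is piecewise linear, with values $1-a/2$, $1-a/2$, $a/2$, $0$ at the nodes $0$, $a$, $2-a$, $2+a$. Comparison at these nodes shows that
\[
\Lambda_a(x)\ge(1-a/2)(1-|x|/s)_+,\qquad s=\frac3{2-a}\le3 .
\]
Conditioning on $|u_n|=a$ and using \eqref{eq:tri},
\[
\lambda\ge\frac{0.402\,(n+1)}{\sqrt{H^2/2+(n-1)/2+3/4}} .
\]
This exceeds $1.05$ for $n\ge5$, and also for $n=3$ with $H\le1$.

For $n=3$ and $1\le H\le\sqrt3$, both $\Lambda*\mu$ and, by \eqref{eq:two}, $\varphi_H*\mu*\mu$ are unimodal. Adding a fourth bias therefore lowers the expectation of $\Lambda$. Then \eqref{eq:tri} gives $\lambda\ge2.144/\sqrt{23/6}>1.09$.

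\emph{The case $n=1$.} Here $H\le1$. Put $R_H(a)=2\E\Lambda(h+a)$ and $X=h+u_1+u_2$. The fixed point equation gives $\lambda\ge\E R_H(\cl X)$. For $|a|\le1$, $R_H(a)$ is nonincreasing in $H$ because $\Lambda_{|a|}$ is unimodal. It is concave in $a$ on this interval, because
\begin{equation}\label{eq:R2}
R_H''(a)=\varphi_H(a+2)+\varphi_H(a-2)-2\varphi_H(a).
\end{equation}

Let $H\le0.9$. From $2\Lambda(y)=2-|y|+(|y|-2)_+$ we get $R_H(0)\ge2-\E|h|>1.28$ and $R_H(1)\ge1-\E(h-1)_+>0.938$. By \eqref{eq:tri}, $\E(1-|X|)_+>0.219$. Concavity then gives $\lambda>0.938+0.342\times0.219>1.01$.

Let $0.9\le H\le1$. The function $R_1$ has a nonnegative Fourier transform, so it lies above its Taylor polynomial of degree six, as the cosine does. Using \eqref{eq:R2} with $\varphi_1(0)=0.398942\ldots$, $\varphi_1(2)=0.053990\ldots$ and $R_1(0)=1.21909\ldots$, we find for $|a|\le1$
\begin{align*}
R_H(a)&\ge1.219-0.345a^2+0.0467a^4-0.0041a^6\ \ge\ 0.9166+f(a),\\
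f(a)&=(1-a^2)(0.3024-0.0426a^2).
\end{align*}
Extend $f$ by zero, so that $\lambda\ge0.9166+\E f(X)$.

Since $f$ is unimodal with support $[-1,1]$, its Fourier transform is nonnegative for $|\xi|\le\pi$ and is bounded in modulus by $2f(0)/|\xi|$. The characteristic function of $u_1+u_2$ lies in $[0,1]$. So raising the standard deviation of $h$ to $1$, with the biases fixed, increases $\E f(X)$ by at most
\[
\frac1\pi\int_\pi^\infty\frac{2f(0)}{\xi}e^{-0.405\xi^2}d\xi\le\frac{0.6048}{0.81\,\pi^3}e^{-0.405\pi^2}<0.0005 .
\]
At $H=1$, Lemma~\ref{lem:comp}(i) shows that $\E f(X)$ is smallest when both biases are uniform signs. In that case $X$ has density
\[
p(x)=\tfrac12\varphi_1(x)+\tfrac14\varphi_1(x-2)+\tfrac14\varphi_1(x+2)\ge0.2264-0.0593x^2 ,
\]
where we used $p(x)\ge p(0)+p''(0)x^2/2$, valid because $p$ has a nonnegative Fourier transform. As $\int f=0.39184$ and $\int x^2f<0.07578$, we obtain $\int fp>0.0842$. Altogether $\lambda>0.9166+0.0842-0.0005>1$.
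\end{proof}

\subsection{The critical field}
\begin{proof}[Proof of Proposition~\ref{prop:Hc}]
Let $H^2\ge k-1$. In \eqref{eq:parts}, with $Z$ equal to $h$ plus $k-1$ symmetric biases,
\[
|f(a-x)-f(a+x)|\le2ax\|f''\|_\infty\le\frac{2ax}{\sqrt{2\pi}H^3}.
\]
Hence $T$ contracts symmetric laws, in the uniform distance between the distribution functions of $|u|$, by the factor $k/(\sqrt{2\pi}H^3)\le2/\sqrt{2\pi}<1$. So $\mu_H$ exists, is unique, and is weakly continuous in $H$. By Lemma~\ref{lem:comp}(i), $T$ preserves $\preceq$. Iterating, we have for symmetric $\nu$
\begin{equation}\label{eq:sub}
\nu\preceq T\nu\ \Longrightarrow\ \nu\preceq\mu_H,\qquad
T\nu\preceq\nu\ \Longrightarrow\ \mu_H\preceq\nu .
\end{equation}

\emph{Monotonicity.} Let $H'>H$. Adding Gaussian noise to a variable with unimodal density makes it less peaked. So $T_{H'}\mu_H\preceq\mu_H$, and $\mu_{H'}\preceq\mu_H$ by \eqref{eq:sub}. The operator $K$ preserves unimodality, so its top eigenfunction $\psi$ at $H'$ is unimodal. With $\|\psi\|_2=1$,
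\[
\lambda(\mu_{H'})=k\,\E(\psi*\psi)(h'+u'_1+\dots+u'_{k-1}),\qquad h'\sim\varphi_{H'},\ u'_i\sim\mu_{H'} .
\]
Replacing $\mu_{H'}$ by $\mu_H$ does not decrease this expression, and then replacing $H'$ by $H$ increases it strictly. The result is a Rayleigh quotient at $H$.

Thus $\lambda(\mu_H)$ is continuous and strictly decreasing. It exceeds $1$ at $H^2=k-1$ by Lemma~\ref{lem:weak}, and it is at most $2k/(\sqrt{2\pi}H)$. This defines $H_C$ and, together with Lemma~\ref{lem:weak}, proves (i).

\emph{Extreme boundary conditions.} For (ii), suppose that $\mu_+$ is not symmetric. We show that $\lambda(\mu_H)>1$. Let $\mu_-$ be the reflection of $\mu_+$, and put $\nu_s=s\mu_++(1-s)\mu_-$ and $\bar\mu=\nu_{1/2}$. By Lemma~\ref{lem:comp}(ii), each $T^r\delta_1$ leans right, and hence so does $\mu_+$. Therefore
\[
D(x)=\mu_+((x,\infty))-\mu_-((x,\infty))
\]
is, up to a null set, a nonzero unimodal function supported on $[-1,1]$. Subtracting the fixed point equations for $\mu_\pm$ gives, for $|x|<1$,
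\[
D(x)=k\int_0^1\big(\varphi_H*\nu_s^{*(k-1)}*D\big)(x)\,ds .
\]
Let $Z(\nu)$ denote $h$ plus $k-1$ biases of law $\nu$. Either $\nu_s$ or its reflection leans right, so $Z(\nu_s)\preceq Z(\bar\mu)$. Since $D*D$ is unimodal,
\begin{equation}\label{eq:D}
\|D\|_2^2=k\int_0^1\E(D*D)(Z(\nu_s))\,ds\le k\,\E(D*D)(Z(\bar\mu)).
\end{equation}

Symmetrizing the biases in $\mu_+=T\mu_+$ gives $\bar\mu\preceq T\bar\mu$, so $\bar\mu\preceq\mu_H$. Moreover $\bar\mu\ne T\bar\mu$. Indeed, the density $f$ of $Z(\mu_+)$ is analytic and not even, so the first symmetrization makes \eqref{eq:sym} strictly positive.

If $Z'$ is $h$ plus $k-2$ symmetric biases, then $a\mapsto\E(D*D)(Z'+a)$ is unimodal, analytic and nonconstant. It is therefore strictly decreasing for $a>0$. So the right side of \eqref{eq:D} increases strictly when $\bar\mu$ is replaced by $\mu_H$. This gives $\|D\|_2^2<\lambda(\mu_H)\|D\|_2^2$ and proves (ii).

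Finally, $m$ is the decreasing limit of the continuous functions of $H$ obtained by using $T^r\delta_1$ in \eqref{eq:m}. It is thus upper semicontinuous, and (iii) follows from $m(H_C)=0$.
\end{proof}

Given a symmetric fixed point $\mu$, Kolmogorov's theorem provides stationary cavity fields on the $k$-ary tree:
\[
x_v=h_v+\sum_{v'\text{ child of }v}\cl(x_{v'}),\qquad \cl(x_v)\sim\mu .
\]
Call $v$ \emph{open} if $|x_v|<1$. These are exactly the spins that follow their parent when it is flipped.

\begin{lemma}\label{lem:survive}
If $\lambda(\mu)>1$, then with positive probability an infinite path of open vertices starts at the root.
\end{lemma}

\begin{proof}
Let $p$ be the density of $x_v$, and let $\psi$ be the top eigenfunction of $K$. The ratio $\psi/p$ is bounded above and below on $[-1,1]$. Given the cavity fields down to depth $n$, the subtrees at that depth are independent, each conditioned on its own $x_v$. For $|y|<1$, the joint density of the cavity fields of a parent and a child is $g(x-y)p(y)$. Hence
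\[
M_n=\lambda^{-n}\sum_v\frac{\psi(x_v)}{p(x_v)},
\]
summed over the endpoints of open paths of length $n$ from the root, is a martingale with positive mean. By conditional independence, $\E(M_{n+1}-M_n)^2\le C\lambda^{-n}\E M_n$. So $M_n$ converges in $L^2$ to a limit that is not almost surely zero.
\end{proof}

\subsection{Size of the droplets}
To control the gap with high probability, we need to allow a reweighting of the disorder. For $j=1,2,\dots$, let $\omega_j$ be a bounded positive function of the Hamiltonian of a sample of size $N=N_j\to\infty$. Assume that it is invariant under relabelling of the sites and that
\begin{equation}\label{eq:slow}
|\log\omega_j(\cH)-\log\omega_j(\cH')|\le\frac2j\max_\sigma|\cH(\sigma)-\cH'(\sigma)| .
\end{equation}
Let $\tP$ have density $\omega_j/\E\omega_j$ with respect to $\P$. Limits below are taken as $j\to\infty$, and $o_P(1)$ refers to $\tP$. Condition \eqref{eq:slow} has two consequences:
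\begin{itemize}
\item[(T1)] Given the graph and the rest of the disorder, any bounded number of fields and couplings have their original law, up to a uniform $o(1)$ in total variation.
\item[(T2)] Rewiring a bounded number of edges changes the weight by a uniform factor $1+o(1)$.
\end{itemize}

\begin{proposition}\label{prop:drop}
Let $H<H_C$, and assume that (G1) and (G2) hold under $\tP$. Then $\liminf_j\tE|S_1|/N>0$.
\end{proposition}

Steps 1 and 2 of the proof justify the cavity method at zero temperature, in the spirit of the positive temperature arguments of \cite{CP}. Step 3 is a mass transport argument, inspired by the relation between mean degree and number of ends in \cite{AL}.

\begin{proof}
Suppose that $\tE|S_1|/N\to0$ along a subsequence.

Number the edges at each vertex in a uniformly random order. A \emph{port} is a pair $e=(v,p)$ with $1\le p\le z$. It leads to a vertex $a(e)$ through a coupling $J_e$. For a forest $B$ on $[n]=\{1,\dots,n\}$ with specified ports, call the other ports of $[n]$ \emph{free}. Let $\cG_B$ be the event that $G$ contains $B$ and that the free ports lead to distinct, pairwise non-adjacent vertices outside $[n]$. For the forest without edges, $\tP(\cG_\emptyset)\to1$ by (G1).

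\emph{Step 1: the cavity spins decouple.} Fix $n\ge2$ and work on $\cG_\emptyset$. Remove $[n]$ from the graph, and let $\mathcal E(s)$ be the minimum energy of the remaining system when the $zn$ spins $a(e)$ are fixed to $s_e$. As a function of two of these spins, with the others fixed, $\mathcal E$ is affine up to a term $-I\,s_es_{e'}$. We claim that every such $I$ is $o_P(1)$.

Suppose first that $e$ and $e'$ belong to different vertices, and put $a=a(e)$, $a'=a(e')$. The coefficient $I$ does not depend on the fields on $[n]$ or on its neighbors. With probability bounded below, these fields pin all of $[n]$, and pin each neighbor other than $a,a'$ to its prescribed value.

In the full system, the effective field at $a'$ given $\sigma_a=\pm1$ is then $h_{a'}+\beta\pm I$, with $|\beta|+|I|\le z$. So $a'\in S_a$ whenever $|h_{a'}+\beta|<|I|$. By (T1),
\[
\tP(a'\in S_a,\ \cG_\emptyset)\ge c_n\,\tE\big[|I|\,;\cG_\emptyset\big]-o(1),\qquad c_n>0 .
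\]
By relabelling invariance, $a$ and $a'$ may be sampled as uniform neighbors of two uniform distinct vertices. Since $G$ is regular, the left side is at most $\tE|S_1|/(N-1)$, which tends to zero.

Now permute the attachments of the $zn$ ports, carrying the couplings along with the vertices $a(e)$. This leaves the remaining system unchanged and preserves $\P$ on $\cG_\emptyset$. By (T2) it preserves $\tP$ asymptotically. The claim therefore holds for all pairs of ports, and
\begin{equation}\label{eq:add}
\mathcal E(s)=\mathrm{const}-\sum_ex_es_e+o_P(1),
\end{equation}
where $x_e$ is the effective field at $a(e)$ in $G\setminus[n]$.

\emph{Step 2: the biases follow a symmetric fixed point.} For a port $e$ at $v$, let $u_e$ be $J_e$ times $\cl$ of the effective field at $a(e)$ in $G\setminus\{v\}$. Restoring the other vertices of $[n]$ only adds terms in the other cavity spins. So \eqref{eq:add} gives $u_e=J_e\cl(x_e)+o_P(1)$.

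Pass to a subsequence along which all finite families of the $u_e$ converge in law. The limit is exchangeable by the permutation argument above. By (T1) for the $J_e$, it is also invariant under independent sign changes. By de Finetti's theorem, the limiting biases are independent with law $\mu$, conditionally on a random symmetric law $\mu$.

Given a forest $B$, rewire a graph in $\cG_\emptyset$ as follows. For each edge of $B$, with ports $e$ and $e'$, join these ports to each other and join $a(e)$ to $a(e')$. The two new edges receive the couplings $J_e$ and $J_{e'}$. The result is in $\cG_B$. If $B$ has $l$ edges, every graph in $\cG_B$ has $(1+O(1/N))(zN)^l$ preimages: one chooses $l$ oriented edges, and all choices far from $[n]$ and from each other are allowed. By (T2), the rewired sample has law $\tP(\,\cdot\,|\,\cG_B)$, up to $o(1)$ in total variation.

By \eqref{eq:add}, its energy, minimized over the spins outside $[n]$, is
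\begin{equation}\label{eq:local}
\mathrm{const}-\sum_{\langle v,v'\rangle\in B}J_{vv'}\sigma_v\sigma_{v'}
-\sum_{v\le n}\Big(h_v+\sum_{e\text{ free at }v}u_e\Big)\sigma_v+o_P(1).
\end{equation}
By (T1), the fields and couplings of $B$ are asymptotically independent of these $u_e$ and have their original laws.

We use two choices of $B$: a ball around vertex $1$, and a single edge at vertex $1$ together with isolated vertices. In either case (G1) shows that, with probability $1-o(1)$, a sample from $\tP$ can be relabelled so as to lie in $\cG_B$, keeping vertex $1$ and the isolated vertices fixed. Thus \eqref{eq:local} also describes these neighborhoods under $\tP$ itself.

Take $B$ to be the edge joining the port $(1,1)$ to vertex $2$, with $3,\dots,n$ isolated. Rewiring changes the biases at $3,\dots,n$ by $o_P(1)$, and turns $u_{(1,1)}$ into
\[
J_{12}\cl\Big(h_2+\sum_{e\text{ free at }2}u_e\Big)+o_P(1).
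\]
The limiting joint law of these biases must be the same as before. As $n\to\infty$, the biases at $3,\dots,n$ determine $\mu$. Given $\mu$, the bias $u_{(1,1)}$ thus has both law $\mu$ and law $T\mu$. Hence $\mu=T\mu$ almost surely.

\emph{Step 3: counting edges.} For a vertex set $S$, let $S^{(L)}$ be the result of $L$ rounds of deleting all vertices of degree at most one from the induced subgraph. Put
\[
d_L(S,i)=\big(\deg_{S^{(L)}}(i)-2\big)\one_{\{i\in S^{(L)}\}} .
\]
On the event in (G2), the average of $d_L(S,i)$ over $i\in S$ is at most $2\eta$ if $|S|\le\delta_0N$. It is always at most $z$.

Apply Lemma~\ref{lem:exact}(ii) with $A=\omega_jd_L$. Since $|\theta_i|\le z$, \eqref{eq:slow} shows that $\omega_j$ evaluated at $h^{(i)}$ equals its average over $h_i$, up to a uniform factor $1+o(1)$. We have $|S_1|/N\to0$ in probability and $\eta$ is arbitrary. Therefore
\begin{equation}\label{eq:transport}
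\limsup_j\tE\big[\varphi_H(\theta_1)\,d_L(S_1,1)\big]\le0 .
\end{equation}

The variable $d_L(S_1,1)$ depends only on the part of $S_1$ within distance $L+1$ of vertex $1$. Take this ball as $B$ in \eqref{eq:local}. The limiting tree problem has almost surely unique constrained minimizers, so the error term does not affect them in the limit. The limit is described by $z$ copies of the stationary tree, independent given $\mu$, attached to a root $o$. The droplet $\mathcal S$ consists of $o$ and the vertices reached from it through open vertices, and $\theta_1$ becomes $-(u_1+\dots+u_z)$.

Let $\kappa$ be the number of infinite branches of $\mathcal S$ at $o$. Exactly the vertices on doubly infinite paths survive all rounds of deletion, so $d_L(\mathcal S,o)\to(\kappa-2)_+$ as $L\to\infty$. Bounded convergence in \eqref{eq:transport} gives
\[
\E\big[\varphi_H(u_1+\dots+u_z)\,(\kappa-2)_+\big]\le0 .
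\]
But Proposition~\ref{prop:Hc}(i) and Lemma~\ref{lem:survive} show that $\kappa=z\ge3$ with positive probability. This is a contradiction.
\end{proof}

\section{Results}
\label{sec:results}
\begin{theorem}
Let $z\ge3$, and let $H_C$ and $m(H)$ be as in Sec.~\ref{sec:model}.
\begin{itemize}
\item[(a)] If $0<H<H_C$, there are $\delta,c>0$, depending only on $z$ and $H$, such that for every $\epsilon>0$ and every $w\in[1-\delta,1]$,
\[
c\le\liminf_{N\to\infty}Y_{N,\epsilon}(w)\le\limsup_{N\to\infty}Y_{N,\epsilon}(w)\le\frac{\sqrt{2/\pi}}{H}.
\]
Consequently, for every $t>0$,
\begin{equation}\label{eq:gap}
\liminf_{N\to\infty}\P\big(\exists\,\sigma:\ q(\sigma)<1-\delta,\ \Delta(\sigma)<t\big)\ge1-e^{-ct/2}.
\end{equation}
\item[(b)] If $H>0$ and $w<1-2m(H)$, there is $c'>0$ such that, for every $\epsilon>0$, $Y_{N,\epsilon}(w)\le e^{-c'N}$ for all large $N$. Here $m(H)\to0$ as $H\uparrow H_C$.
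\item[(c)] If $H\ge H_C$, the bound in (b) holds for every $w<1$, while for every $\epsilon>0$
\[
\lim_{N\to\infty}Y_{N,\epsilon}(1)=\chi(H):=2\,\E\varphi_H(u_1+\dots+u_z)>0,\qquad u_i\sim\mu_H .
\]
\end{itemize}
\end{theorem}

\subsection{Computation of $Y(w)$ below $H_C$}
We prove (a). The upper bound is \eqref{eq:upper}. For the lower bound we treat bounded and large $\epsilon$ separately.

\emph{Bounded $\epsilon$.} Proposition~\ref{prop:drop} with $\omega_j=1$ applies to every sequence of sizes. So there is $\delta_1>0$ such that $\P(|S_1|\ge\delta_1N)\ge\delta_1$ for all large $N$.

If $\epsilon^*<\epsilon/2$ and $|S^*|\ge\delta_1N$, the configuration reached at the first jump shows that
\[
W_\epsilon\le1-\frac{2|S^*|}{N}\Big(1-\frac{\epsilon^*}{\epsilon}\Big)<1-\delta_1 .
\]
In Lemma~\ref{lem:exact}(iii) we have $\varphi_H(\theta_i)\ge\varphi_H(z)$, and $\|h^{(i)}\|_1\le NH$ with probability tending to one. Using $-\log Q\ge1-Q$, we find
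\begin{equation}\label{eq:small}
\liminf_NY_{N,\epsilon}(1-\delta_1)\ge\delta_1\varphi_H(z)\,e^{-\epsilon/(2H)} .
\end{equation}

\emph{Large $\epsilon$.} Let $\Gamma_j$ be the minimum of $\max(\Delta(\sigma),\Delta(\tau))$ over the pairs $\sigma,\tau$ that differ on at least $N/j$ sites. It is a $2$-Lipschitz function of the Hamiltonian in the maximum norm. We claim that there is an integer $j$ such that
\begin{equation}\label{eq:moment}
\limsup_N\E\exp\big(\min(\Gamma_j,t)/j\big)\le j\qquad\text{for all }t>0 .
\end{equation}

Otherwise, for every $j$ there is $t_j$ such that $\omega_j=\exp(\min(\Gamma_j,t_j)/j)$ has $\E\omega_j>j$ for infinitely many $N$. These weights satisfy \eqref{eq:slow} and $1\le\omega_j\le e^{t_j/j}$. Choose such a size $N_j\ge j$ so large that the events in (G1) for $n,r\le j$ and in (G2) for $\eta=1,\frac12,\dots,\frac1j$ fail with total probability at most $e^{-t_j/j}/j$. Then (G1) and (G2) hold under $\tP$.

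Since $\omega_j\le e$ on $\{\Gamma_j\le j\}$, we have $\tP(\Gamma_j\le j)\le e/j$. If $|S_1|\ge N/j$, the two constrained minimizers give $\Gamma_j\le2|b_1|\le2|h_1|+2z$. The last quantity is tight under $\tP$ by (T1). Hence $\tP(|S_1|\ge N/j)\to0$, contradicting Proposition~\ref{prop:drop}. This proves \eqref{eq:moment}.

Fix this $j$. One of the two configurations that realize $\Gamma_j$ has $q\le1-1/j$, so $W_\epsilon\le1-1/j+\Gamma_j/\epsilon$. Markov's inequality gives
\[
\limsup_NQ_{N,\epsilon}\Big(1-\frac1{2j}\Big)\le\limsup_N\P\Big(\Gamma_j\ge\frac{\epsilon}{2j}\Big)\le j\,e^{-\epsilon/(2j^2)} .
\]
Thus $\liminf_NY_{N,\epsilon}(1-1/(2j))\ge1/(4j^2)$ whenever $\epsilon\ge4j^2\log j$. For smaller $\epsilon$ we use \eqref{eq:small}. This proves the lower bound with $\delta=\min(\delta_1,1/(2j))$.

Finally, $W_\epsilon<1-\delta$ requires a configuration with $q<1-\delta$ and $\Delta<2\epsilon$. Taking $\epsilon=t/2$ gives \eqref{eq:gap}. \qed

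\subsection{Finite-size scaling}
We prove (b) and (c). Suppose that the ball of radius $r$ around $v$ induces a tree, and gauge its couplings to $+1$. Whatever the spins outside the ball, the effective field at $v$ lies between the values $b^-$ and $b^+$ obtained when all incoming biases are $-1$ or $+1$. Each of $b^+$ and $-b^-$ is distributed as $h$ plus $z$ biases of law $T^r\delta_1$.

Call $v$ \emph{rigid} if its ball is a tree and either $b^-\ge\eta$ or $b^+\le-\eta$. The probability of this event tends to $1-m(H)$ when $N\to\infty$, then $\eta\to0$, then $r\to\infty$.

Write $w=1-2m(H)-6\rho$ with $\rho>0$. Choose $r$ and $\eta$ so that the expected fraction of non-rigid vertices is at most $m(H)+\rho$ for large $N$. Their number changes by a bounded amount when one field or coupling is changed, or when two edges are switched. Azuma's inequality in the pairing model \cite{Wor} shows that their fraction is at most $m(H)+2\rho$, except with exponentially small probability. The same holds after conditioning on simplicity.

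On this event, a configuration $\sigma$ with $q(\sigma)<w$ disagrees with $\sigma^0$ on at least $\rho N$ rigid vertices. Among them we can select $c_1N$ at mutual distances greater than $2r+1$, where $c_1>0$ depends only on $\rho,r,z$. Optimizing $\sigma$ inside each of their balls lowers the energy by at least $2\eta$ per ball. The gains add, since the balls are not adjacent. Thus
\[
\Delta(\sigma)\ge2\eta c_1N\qquad\text{whenever }q(\sigma)<w .
\]
For large $N$ this implies $W_\epsilon\ge w$. Together with Proposition~\ref{prop:Hc}, it proves (b) and the first claim of (c).

For $H\ge H_C$, the non-rigid fraction can be made arbitrarily small, and $\sigma^0_v=\sgn b^+$ at every rigid vertex. The law of large numbers for local functions then gives, in probability,
\[
\frac{h\cdot\sigma^0}{N}\longrightarrow\E\big[h\,\sgn(h+u_1+\dots+u_z)\big]=H^2\chi(H).
\]
Comparing $\sigma^0$ with $-\sigma^0$ shows that $h\cdot\sigma^0\ge0$. Bounded convergence in \eqref{eq:atom} completes (c). \qed

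\section{Conclusions}
\label{sec:end}
Let $w_C(H)$ be the supremum of the values $w\le1$ at which $Y_{N,\epsilon}(w)\to0$ for all $\epsilon$. We have shown that
\[
w_C(H)=1\quad(H\ge H_C),\qquad 1-2m(H)\le w_C(H)<1\quad(H<H_C).
\]
So the transition suggested by the data of \cite{DP} exists at every connectivity $z\ge3$, is located at the cavity instability, and is continuous in the sense that $w_C(H)\to1$ as $H\uparrow H_C$.

For $H\ge H_C$ the order parameter is determined completely. It is zero for $w<1$ and jumps to $\chi(H)$ at $w=1$, for every $\epsilon$. The jump comes from excitations of $o(N)$ spins. Any residual signal at a fixed $w<1$ in this phase is therefore a finite-size effect. The exponential convergence at small $w$, which was postulated in \cite{DP}, holds throughout $w<1-2m(H)$.

For $H<H_C$ we have proved the scaling $-\log Q\propto\epsilon$ of \cite{FP} up to constant factors, uniformly in $\epsilon$, for $w$ near $1$. We have not proved that $Y_{N,\epsilon}(w)$ converges in this phase, that its limit is exactly independent of $\epsilon$, or that the states are ultrametric. The constants $\delta$ and $c$ come from a compactness argument and are not explicit. Finding their behavior near $H_C$ would be a natural next step.

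\end{document}
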